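\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\mf}{\mathfrak}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathscr B}
\newcommand{\sX}{\mathscr X}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}

\title[Irreducible lattices in the critical dimension]{Smooth actions of irreducible lattices in the critical dimension: classification and finiteness without property (T)}
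\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$ of real rank at least two, and let $v(G)$ be the least dimension of a flag manifold of $G$. We show that a smooth action of $\Gamma$ on a closed connected manifold of dimension at most $v(G)$ either has subexponential growth of derivatives or finitely covers the standard action on a flag manifold. The group $G$ need not be split and may have factors of rank one.

When $G$ has no such factors, this classifies the non-isometric actions in the critical dimension. When $\Gamma$ has a non-abelian unipotent subgroup, we show without property (T) that subexponential growth forces finite image. For example, the only infinite actions of a non-uniform irreducible lattice in $\mathrm{SU}(n,1)^k$, $n,k\ge2$, in dimension at most $2n-1$ are the $k$ standard actions on $S^{2n-1}$.
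\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}

This paper has two aims. The first is to determine the smooth actions of a higher-rank lattice in the lowest dimension in which the ambient group acts on a compact manifold. The second is to include irreducible lattices in groups with rank-one factors, where the usual approach to Zimmer's conjecture breaks down. We begin with the background to each.

\subsection{Actions in the critical dimension}
Let $G$ be a semisimple Lie group whose simple factors all have real rank at least two. Zimmer's conjecture predicts that a lattice in $G$ acts only isometrically in dimension less than $v(G)$, the least dimension of a flag manifold $G/Q$. Brown, Fisher, and Hurtado proved this for split groups \cite{BFH1,BFH2}. An, Brown, and Zhang added the complex groups and several other families \cite{ABZ}.

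In dimension $v(G)$ one expects the flag manifolds and their finite covers to be the only further examples. Brown, Rodriguez Hertz, and Wang established this for split groups such as $\mathrm{SL}(n,\R)$ \cite{BRW3}. For $\mathrm{SL}(n,\R)$, Rodriguez Hertz and Wang have since studied real-analytic actions in the next dimension \cite{RW}. The classification rests on counting restricted roots, which accounts for all of $\dim G/Q$ only when the root spaces are one-dimensional. To our knowledge it has remained open for general non-split groups.

\subsection{Rank-one factors}
An irreducible lattice in $\mathrm{SU}(n,1)\times\mathrm{SU}(n,1)$ is superrigid, so the same picture is expected for it. On the circle, Ghys classified the actions of all irreducible higher-rank lattices \cite{Gh}. For non-uniform lattices, area-preserving actions on surfaces were treated by Polterovich and by Franks and Handel \cite{Po,FH}.

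In higher dimensions there are three obstacles. A rank-one factor has a single positive root up to scaling, so counting roots gives only the bound $\dim M\ge1$. Zimmer's cocycle superrigidity theorem requires an irreducibility hypothesis on the measure. Finally, strong property (T), which converts slow growth of derivatives into an invariant metric, is unavailable. We remove the first two obstacles for all irreducible lattices, and the third for those with a non-abelian unipotent subgroup.

\subsection{Origins of the arguments}
Our starting point is an idea of Brown and Rodriguez Hertz \cite{BRH}. The classical invariance principle \cite{Cr,AV} yields holonomy invariance of fiber measures when no fiber exponent is negative. They allow negative exponents, and show that holonomy invariance is equivalent to equality of two conditional entropies, the transverse one and the standard one \cite[Thm.~4.17]{BRH}. Along a coarse Lyapunov foliation of a higher-rank abelian action, this equality is supplied by the entropy product formula of \cite{BRW2}. Our leaves are not compact fibers, so we prove the version of the criterion that we need in \S\ref{s:inv}. Its conclusion is a nonlinear form of the Einsiedler--Katok product lemma \cite{EK}; see \cite{KRH} for an earlier nonlinear case. The proof is related to Berg's theorem on joinings with additive entropy \cite{Be} and to an inequality for rectangles in \cite{KRV}.

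We then find symmetries of leafwise measures, in the spirit of Katok and Spatzier \cite{KSp}. Their argument needs an element acting with bounded distortion on leaves, whereas we have only subexponential distortion. For one-dimensional fiber leaves this difficulty is overcome in \cite{ABZ}. In \S\ref{s:main} we treat all dimensions by showing that the distortion carries a sublinear amount of information.

The averaging in \S\ref{ss:count} comes from \cite{BFH1,ABZ}, and \S\ref{ss:class} follows the strategy of \cite{BRW3}. The argument in \S\ref{s:heis} combines the classical estimate of Bochner and Montgomery for powers of a diffeomorphism with a pigeonhole argument like that of \cite{HKR}.

\subsection{Brief outline}
The results are stated in \S\ref{s:results}. In \S\ref{s:susp} we reduce the classification to one technical statement, Theorem~\ref{t:tech}, which is proved in \S\S\ref{s:prep}--\ref{s:main}. The finiteness theorem is proved in \S\ref{s:heis}, which can be read independently.

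\section{Formulation of results for lattice actions}\label{s:results}

\subsection{Standing assumptions}
Throughout, $G$ is a connected semisimple Lie group with finite center, no compact factors, and real rank at least $2$, and $\Gamma\subset G$ is an irreducible lattice. We write $v(G)$ for the least codimension of a proper parabolic subgroup. Let $M$ be a closed connected manifold and let $\alpha\colon\Gamma\to\Diff^\infty(M)$ be an action.

The action has \textbf{subexponential growth} if for every $\epsilon>0$ there is $c_\epsilon$ with
\[
\sup_{p\in M}\|D_p\alpha(\gamma)\|\le c_\epsilon e^{\epsilon|\gamma|}\qquad(\gamma\in\Gamma),
\]
where $|\gamma|$ is the word length. It is \textbf{standard} if there are a proper parabolic subgroup $Q$ and a smooth $\Gamma$-equivariant finite covering $M\to G/Q$. These two properties exclude each other.

\subsection{Classification}

\begin{theorem}\label{t:main}
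If $\dim M\le v(G)$, then $\alpha$ has subexponential growth or is standard.
\end{theorem}

Under subexponential growth, a stationary measure for a finitely supported generating random walk has zero exponents, and so is invariant \cite{Cr}. If $G$ has no rank-one factors, subexponential growth gives an invariant Riemannian metric, by strong property (T) \cite{dlS} and \cite[Thm.~2.4]{BFH1}. We obtain the following.

\begin{corollary}\label{c:main}
Suppose $\dim M\le v(G)$ and $\alpha$ is not standard. Then $\alpha$ preserves a probability measure. If every simple factor of $G$ has real rank at least $2$, then $\alpha$ preserves a Riemannian metric.
\end{corollary}

For instance, let $\Gamma$ be an irreducible lattice in $\mathrm{SO}^+(n,1)^k$ with $n\ge3$ and $k\ge2$. An action of $\Gamma$ in dimension at most $n-1$ with no invariant probability measure is smoothly conjugate to one of its $k$ standard conformal actions on $S^{n-1}$.

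\subsection{Finiteness without property (T)}
The next statement holds in every dimension.

\begin{theorem}\label{t:heis}
Let $f,g\in\Diff^\infty(M)$ commute with $z=[f,g]$. Suppose that for every $r$ the $C^r$ norms of $f^n$, $g^n$, and $z^n$ are $|n|^{o(1)}$ as $|n|\to\infty$. Then $z$ has finite order.
\end{theorem}

\begin{corollary}\label{c:finite}
Suppose $\Gamma$ has a non-abelian unipotent subgroup. If $\alpha$ has subexponential growth, then $\alpha(\Gamma)$ is finite. Consequently:
\begin{enumerate}
\item if $\dim M<v(G)$, then $\alpha(\Gamma)$ is finite;
\item if $\dim M=v(G)$, then $\alpha(\Gamma)$ is finite or $\alpha$ is standard.
\end{enumerate}
\end{corollary}

\begin{proof}
There are two unipotent elements of $\Gamma$ whose commutator is a non-trivial unipotent element commuting with both. The $n$th power of a unipotent element has word length $O(\log|n|)$ \cite{LMR}. Subexponential growth passes from first derivatives to all derivatives \cite[Lem.~6.4]{FM2}. By Theorem~\ref{t:heis} the kernel of $\alpha$ is infinite, so it has finite index by the normal subgroup theorem \cite{Ma}. Now apply Theorem~\ref{t:main}.
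\end{proof}

The hypothesis holds whenever $\Gamma$ is non-uniform and $G$ has a factor locally isomorphic to $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$ with $n\ge2$, or to $F_4^{-20}$. Indeed, $\Gamma$ then contains a lattice in a horospherical subgroup that meets every factor non-trivially. A concrete example is $\mathrm{SU}(n,1;\Z[\sqrt2,i])$, for which $v(G)=2n-1$. This group does not have property (T).

\subsection{Comments on hypotheses and remaining cases}
Irreducibility is necessary: a product of two hyperbolic lattices, one of which maps onto a free group, has many actions on the circle. We use $C^\infty$ regularity for normal forms and in \S\ref{s:heis}, whereas \cite{BFH2,ABZ} need only $C^{1+\text{H\"older}}$.

Suppose $G$ has a rank-one factor and all unipotent subgroups of $\Gamma$ are abelian; this includes cocompact $\Gamma$. For non-standard actions we then obtain subexponential growth and an invariant measure, but we do not prove that there is an invariant metric. See \cite{GC} for a related conjecture on cocompact lattices, and \cite{T} for volume-preserving actions of groups with property (T).

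\section{Formulation of results for the suspension}\label{s:susp}

\subsection{The suspension and known results}\label{ss:known}
Let $X=(G\times M)/\Gamma$, with its left $G$-action and the projection $\pi\colon X\to G/\Gamma$. Write $TX=\mf g\oplus E_F$, where $\mf g$ is tangent to the orbits and $E_F=\ker D\pi$. Fix a maximal connected $\R$-split torus $A=\exp\mf a$, with root spaces $\mf g^\gamma$. A \textbf{coarse root} $\chi$ is the set of positive multiples of a root. We put $\mf u^\chi=\bigoplus_{\gamma\in\chi}\mf g^\gamma$ and $U^\chi=\exp\mf u^\chi$.

A probability measure on $X$ is \textbf{admissible} if it is $A$-invariant, $A$-ergodic, and projects to Haar measure. For non-uniform $\Gamma$ we use the norms of \cite{BRW1,BFH2}. By \cite{LMR}, the logarithm of the local $C^r$ norm of $g\in G$ is bounded by a Haar-integrable function on $G/\Gamma$, locally uniformly in $g$. Thus the theory of \cite{BRW2} applies to every admissible $\mu$. We have Lyapunov exponents $\lambda\in\mf a^*$, Oseledec spaces $E^\lambda=\mf g^\lambda\oplus E_F^\lambda$, and coarse Lyapunov manifolds $W^\chi(x)$ tangent to $E^\chi=\bigoplus_{\lambda\in\chi}E^\lambda$. The manifold $W^\chi(x)$ is $U^\chi$-invariant and projects to $U^\chi\pi(x)$. We call $\lambda$ a \textbf{fiber exponent} if $E^\lambda_F\ne0$. Almost every element of $A$ acts ergodically.

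We use the following results. In (K2)--(K5), $\mu$ is admissible.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item If $\alpha$ does not have subexponential growth, some admissible measure has a non-zero fiber exponent \cite[Thm.~D]{BFH2}. That theorem allows rank-one factors.
\item If the coarse root $\chi$ contains no fiber exponent, then $\mu$ is $U^\chi$-invariant \cite[Prop.~5.1]{BRW1}.
\item If $\mu$ is invariant under a simple factor $G_1$ of rank at least $2$ and $\dim M\le v(G_1)$, then the fiber exponents vanish on $\mf a\cap\mf g_1$. This follows from cocycle superrigidity \cite{FM1}, since a non-trivial representation of $\mf g_1$ has dimension greater than $v(G_1)$.
\item Let $a\in A$ have a positive fiber exponent. Let $V,V'$ be unipotent groups generated by root groups, where $V$ centralizes $a$ and normalizes $V'$, and $V'$ preserves $\mu$. Then some admissible measure is $VV'$-invariant and gives $a$ a positive fiber exponent.

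Indeed, as in \cite{BFH1,BFH2}, average $\mu$ along a F{\o}lner sequence of $AV$. The average top exponent of $a$ is unchanged by averaging, and is upper semicontinuous among measures projecting to Haar measure. The $A$-ergodic components of a limit remain $VV'$-invariant by Mautner's lemma.
\item Let $b\in A$ be ergodic, with stable manifolds $W(x)$. Give linear coordinates on $E^\lambda$ the weight $|\lambda(b)|$. There is a measurable family of $C^\infty$ diffeomorphisms $\cH_x\colon W(x)\to T_xW(x)$, with $\cH_x(x)=0$ and $D_x\cH_x=\mathrm{Id}$, with the following property. For $a\in A$, and for $x$ and $y\in W(x)$ in a conull set, the maps $\cH_{ax}\,a\,\cH_x\inv$ and $\cH_y\cH_x\inv$ are polynomial, and composition with them does not increase weighted degree. See \cite[Thms.~2.3, 2.5 and Cor.~2.4]{KS}; only tempered bounds on derivatives are required.
\end{enumerate}

\subsection{Main technical theorem}

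\begin{theorem}\label{t:tech}
Let $\mu$ be admissible and let $\chi$ be a coarse root. Suppose $\mu$ is invariant under $\exp(\R Y_0)$, where $0\ne Y_0\in\mf g^\beta$ and the root $\beta$ is linearly independent of $\chi$. Then almost every $x$ lies on a connected immersed submanifold $O(x)\subset W^\chi(x)$, with tangent space $T_x$ at $x$, such that:
\begin{enumerate}[label=(\alph*)]
\item $O(ax)=aO(x)$ for $a\in A$, and each $\mu$-null set meets almost every $O(x)$ in a set of zero volume;
\item $D\pi(T_x)=\mf u^\chi$;
\item $\mf v=T_x\cap\mf g$ does not depend on $x$, and is spanned by root vectors whose flows preserve almost every ergodic component of $\mu$ under $\ker\chi\subset A$.
\end{enumerate}
\end{theorem}

The invariant bundle $T_x$ is the sum of its intersections with the Oseledec spaces. Hence (b) and (c) give
\begin{equation}\label{e:mult}
\dim E_F^\gamma\ge\dim\mf g^\gamma-\dim(\mf v\cap\mf g^\gamma)\qquad(\gamma\in\chi).
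\end{equation}
In the rest of this section we deduce Theorem~\ref{t:main}.

\subsection{Counting exponents}\label{ss:count}
For rank-one factors, (K3) is replaced by the following form of the centralizer argument of Margulis and Zimmer.

\begin{lemma}\label{l:comm}
Let $H\subset G$ be a connected semisimple subgroup with Lie algebra $\mf s$, commuting with a subgroup $A'\subset A$. Let $\mu$ be admissible, $H$-invariant, and $A'$-ergodic, and let $Z\in\mf a\cap\mf s$. Then the fiber exponents of $\exp Z$, with multiplicity, are the eigenvalues of $Z$ in a representation of $\mf s$.
\end{lemma}

\begin{proof}
The sum of the minimal measurable $A'$-invariant subbundles of $E_F$ is $H$-invariant. Repeating this in the quotient and passing to the associated graded bundle, we may assume $E_F$ is a direct sum of minimal $A'$-invariant subbundles. The algebra $\mathcal C$ of its measurable $A'$-equivariant endomorphisms is then semisimple, and it is finite-dimensional by ergodicity. The group $H$ acts on $\mathcal C$ by automorphisms. Derivations of $\mathcal C$ are inner, so this action is induced by a Lie algebra homomorphism $\rho\colon\mf s\to\mathcal C$.

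Let $E_t$ be the sum, over $\nu\in\R$, of the intersections of the $\nu$-eigenspace of $\rho(Z)$ with the Oseledec space of $\exp Z$ of exponent $\nu+t$. Then $E_F=\bigoplus E_t$. If $[Z,Y]=cY$, then $\rho(Y)$ shifts both the eigenvalue and the exponent by $c$. So the projection onto $E_t$, an element of $\mathcal C$, commutes with $\rho(\mf s)$, and $E_t$ is $H$-invariant. As $H$ has no characters, both the sum of the exponents and the trace of $\rho(Z)$ vanish on $E_t$. Thus $t\dim E_t=0$.
\end{proof}

\begin{proposition}\label{p:count}
Suppose $\dim M\le v(G)$ and $\alpha$ does not have subexponential growth. Then there are a proper parabolic subgroup $Q\supset A$ and an admissible $\mu$ such that:
\begin{enumerate}
\item the fiber exponents, with multiplicity, are the weights of $\mf g/\mf q$;
\item $\mu$ is invariant under every $U^\chi\subset Q$;
\item for every other coarse root, Theorem~\ref{t:tech} applies and $\mf v=0$.
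\end{enumerate}
\end{proposition}

\begin{proof}
Take $\mu$ from (K1), and a simple factor $G_1$ such that some fiber exponent is non-zero on $\mf a_1=\mf a\cap\mf g_1$. By (K2), conclusion (2) will follow from (1).

\medskip\noindent\textit{Case 1: $G_1$ has rank at least $2$.}
Restrict the $2\ell$ coarse roots of $G_1$ to a generic plane in $\mf a_1$; this orders them cyclically. Suppose $\mu$ is invariant under the group $V'$ generated by an arc of $j<\ell$ consecutive coarse roots. The two neighboring root groups normalize $V'$. If a fiber exponent, restricted to $\mf a_1$, is not a multiple of one of these neighbors, then (K4) lengthens the arc and keeps an exponent that is non-zero on $\mf a_1$.

We can begin with any root independent of the given exponent. We can continue while $j\le\ell-2$, since the two neighbors are then independent. If the process stops at $j=\ell-1$, all the restricted exponents are multiples of one root. By (K2), $\mu$ is invariant under the root groups of $G_1$ independent of that root, and these generate $G_1$. In either event we may assume that $\mu$ is invariant under all positive root groups of $G_1$, for some ordering.

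Let $\gamma$ be positive and suppose a non-zero $Y\in\mf g^{-\gamma}$ preserves $\mu$. Together with its image under the Cartan involution, $Y$ generates a copy of $\mf{sl}_2$ preserving $\mu$. So a representative of the reflection in $\gamma$ preserves $\mu$, and hence so does the whole coarse root group of $-\gamma$. The root spaces of $\mf g_1$ preserving $\mu$ are therefore those of a parabolic subalgebra $\mf q_1$, and no other root vector of $\mf g_1$ preserves $\mu$. By (K3), $\mf q_1\ne\mf g_1$. By \eqref{e:mult} the fiber exponents include all the weights of $\mf g_1/\mf q_1$, with multiplicity. There are no others, since $\dim M\le v(G)$. Let $\mf q$ be the sum of $\mf q_1$ and the remaining factors.

\medskip\noindent\textit{Case 2: $G_1$ has rank one.}
Let $A'$ be the part of $A$ in the other factors. By (K4) we may assume $\mu$ is invariant under a root group of another factor, so that Theorem~\ref{t:tech} applies to both coarse roots of $G_1$. Write $\mf u^\pm$ for their Lie algebras. Let $\mf h$ be the Lie algebra of the subgroup of $G_1$ preserving almost every $A'$-ergodic component of $\mu$. It is normalized by $\mf a_1$. If $\mf h\cap\mf u^+=0$ or $\mf h\cap\mf u^-=0$, then \eqref{e:mult} finishes the proof as before. Suppose both are non-zero. We show that $\dim M>\dim\mf u^+=v(G_1)$, which is a contradiction.

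Let $\mf h'=\mf h+\mf a_1$, with radical $\mf r$. The ideal $[\mf h',\mf r]$ consists of nilpotent elements. If it were non-zero, it would have a unique fixed point on the boundary sphere of $G_1$, and $\mf h'$ would fix this point. But non-zero elements of $\mf u^+$ and $\mf u^-$ have no common fixed point. So $\mf h'$ is reductive, and $\mf s=[\mf h',\mf h']\subset\mf h$ is semisimple and contains $\mf h\cap\mf u^\pm$. The $\mf s$-component of a generator of $\mf a_1$ is non-zero, is $\R$-diagonalizable, and commutes with $\mf a_1$. Hence $\mf a_1\subset\mf s$. It follows that $A$ preserves the $A'$-ergodic components, so $\mu$ is $A'$-ergodic. By Lemma~\ref{l:comm}, the fiber exponents on $\mf a_1$ are the weights of a non-trivial representation of $\mf s$.

Normalize the positive roots of $\mf g_1$ to be $1$ and possibly $2$. Let $m_i$ and $s_i$ be their multiplicities in $\mf g_1$ and $\mf s$, and let $d_\nu$ be the multiplicity of the weight $\nu$. Then $d_\nu=d_{-\nu}$, and $d_i\ge m_i-s_i$ by \eqref{e:mult}. Let $\lambda$ be the least positive weight. By $\mf{sl}_2$-theory, no non-zero negative root vector of $\mf s$ annihilates a non-zero vector of weight $\lambda$. Thus, if $s_i>0$, then $d_{\lambda-i}\ge s_i$ and $\lambda-i\le0$. We obtain
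\[
\dim M\ge\sum_{\nu>0}d_\nu+\sum_{i:\,s_i>0}d_{\lambda-i}\ge m_1+m_2=v(G_1).
\]

Suppose equality holds. Then $\lambda\in\{1,2\}$, and the weight $-\lambda$ has the form $\lambda-i$ with $s_i>0$. So $\lambda=1$ and $s_2>0$. Now $-2$ is not a weight, whence $m_2-s_2=d_2=0$, and
\[
m_1-s_1=d_1=d_{-1}=s_2=m_2.
\]
In a rank-one algebra having both roots, the multiplicities are $(2k,1)$, $(4k,3)$, or $(8,7)$. So $m_1$ and $s_1$ are even while $m_2$ is odd, and equality is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:class}
Suppose $\alpha$ does not have subexponential growth, and take $\mu$ and $Q$ from Proposition~\ref{p:count}. Choose a regular ergodic $b\in A$ on which all weights of $\mf g/\mf q$ are negative. Let $N$ be the subgroup contracted by $b$ and let $W(x)$ be the stable manifolds.

\medskip\noindent\textit{Step 1: the fiber measures.}
All fiber exponents of $b$ are negative. By \cite{RuW}, the fiber measures of $\mu$ consist of a fixed finite number $k$ of atoms of equal mass. The basin of $\mu$ under $b$ contains an open subset of almost every fiber, so it has positive volume. The same holds for each translate of $\mu$ by the centralizer of $A$. Distinct translates have disjoint basins, so there are only countably many. The identity component of the centralizer therefore preserves $\mu$, and so does $Q^\circ$.

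Let $X_0$ be the set of atoms over a suitable conull subset of $G/\Gamma$. By recurrence, distinct points of $X_0$ in one fiber have distinct stable manifolds. For $u\in N$ and almost every $x$, the points $b^n\pi(x)$ and $b^nu\pi(x)$ approach each other. They return together infinitely often to a compact set on which the atoms and their local stable manifolds vary continuously. Hence $X_0\cap W(x)$ contains exactly one point $\psi_x(u)$ over $u\pi(x)$. If $y=\psi_x(u)$, then
\begin{equation}\label{e:psi}
\psi_x(u'u)=\psi_y(u').
\end{equation}

\noindent\textit{Step 2: $\psi_x$ is smooth.}
Let $U^\chi\subset N$. If $U^\chi\subset Q$, then $\psi_x(u)=ux$ on $U^\chi$. Otherwise, by Theorem~\ref{t:tech}, $O(x)$ submerges to $U^\chi\pi(x)$ near $x$, and almost all of its points lie in $X_0\cap W(x)$. The submersion is then a local diffeomorphism, and $\psi_x|_{U^\chi}$ agrees with its inverse almost everywhere near the identity. In this case $D\psi_x(\mf u^\chi)=T_x$.

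Put $f_x=\cH_x\circ\psi_x\circ\exp$ on $\mf u^\chi$, and $\Psi_n=\cH_x\,b^{-n}\,\cH_{b^nx}\inv$. Then
\[
f_x=\Psi_n\circ f_{b^nx}\circ\Ad(b^n).
\]
Along returns to a Lusin set, the $\Psi_n$ have bounded degree and at most exponentially large coefficients, and the $f_{b^nx}$ are $C^{r+1}$-bounded on a fixed neighborhood of $0$. Replace $f_{b^nx}$ by its Taylor polynomial of order $r$. For $r$ large, the resulting error tends to zero on compact sets. Thus $f_x$ agrees almost everywhere with a polynomial of bounded degree.

Fix a basis $Y_1,\dots,Y_p$ of root vectors for $N$. By \eqref{e:psi} and (K5), there is $q$ such that $f=\cH_x\circ\psi_x$ is polynomial of degree less than $q$ on almost every line $\exp(\R Y_i)u$. Apply Lagrange interpolation in each direction in turn, with nodes chosen at random in $q$ separated intervals. This writes $f(u)$ as a combination, with bounded coefficients, of the values of $f$ at $q^p$ random points. For $u$ in a compact set, these points stay in a compact set and have bounded densities. With positive probability they all avoid the set where $|f|$ is very large, so $f$ is locally essentially bounded. It solves the elliptic equation $\sum_iY_i^{2q}f=0$ in the sense of distributions, and so agrees almost everywhere with a smooth map.

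\medskip\noindent\textit{Step 3: the covering.}
Let $\Sigma(g)=\{p\in M:[g,p]\in X_0\}$. This is a $\Gamma$-equivariant measurable map from the compact manifold $Q^\circ\backslash G$ to the $k$-element subsets of $M$. By Step 2, for almost every $g$ it agrees almost everywhere with a smooth map on the open set $Q^\circ Ng$. These sets cover $Q^\circ\backslash G$, so we may take $\Sigma$ to be smooth. Its graph $\widehat M\subset(Q^\circ\backslash G)\times M$ is a compact $\Gamma$-invariant manifold that finitely covers $Q\backslash G$.

For each coarse root $\chi$ outside $\mf q$ we have $T_x\cap\mf g=0$, so the fiber component of $D\psi_x$ maps $\mf u^\chi$ isomorphically onto $E_F^\chi$. Thus $\widehat M\to M$ has invertible derivative almost everywhere. Its critical set projects to a closed invariant null subset of $Q\backslash G$, which is empty since $\Gamma$ acts minimally. So $\widehat M\to M$ is a finite covering.

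For $\theta\in Q\backslash G$, let $R(\theta)$ be the uniform measure on the finite set of those $\theta'$ such that some lifts of $\theta$ and $\theta'$ to $\widehat M$ have the same image in $M$. The measure $\int_{G/\Gamma}R(Qg)g\inv\,dg$ is $Q$-invariant, so it is the Dirac mass at the base point. Hence $R(\theta)=\delta_\theta$ almost everywhere, and by continuity everywhere. The covering $\widehat M\to Q\backslash G$ therefore factors through $M$, and $\alpha$ is standard. \qed

\section{Preparatory constructions}\label{s:prep}

Until the end of \S\ref{s:main} we assume the hypotheses of Theorem~\ref{t:tech}.

\subsection{Three foliations}
Choose $a_0\in\ker\chi$ with $\beta(a_0)>0$, such that the only exponents vanishing at $a_0$ are the real multiples of $\chi$. Choose an ergodic $b$ close to $a_0\inv$ with $\chi(b)<0$. Its stable manifolds $W(x)$ are tangent to
\[
E^\chi\oplus\bigoplus_{\lambda(a_0)>0}E^\lambda,
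\]
and the second summand is contracted faster than the first. Write $C(x)=W^\chi(x)$, and let $S(x)$ be the fast stable manifold tangent to the second summand. It projects into $U_S\pi(x)$, where $U_S$ is the subgroup expanded by $a_0$. Note that $U^\chi$ normalizes $U_S$ and that $\exp(\R Y_0)\subset U_S$.

\subsection{A linear model of the quotient}
We linearize the normal forms by passing to polynomial functions, as in \cite{BEFR}. For a matrix $g$ put $|g|=\max(\|g\|,\|g\inv\|)$.

\begin{lemma}\label{l:model}
There are a block-diagonal group $L=\prod_i\mathrm{GL}(D_i,\R)\subset\mathrm{GL}(D,\R)$ and a measurable family of smooth maps $\iota_x\colon W(x)\to\R^D$, with $\iota_x(x)=0$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $x$ and $y\in W(x)$ in a conull set, $\iota_y=\Phi_{x,y}\circ\iota_x$ with $\Phi_{x,y}$ affine and invertible. The fiber of $\iota_x$ through $y$ is $S(y)$, and $\iota_x$ maps $C(y)$ diffeomorphically onto the closed submanifold $\iota_x(W(x))$.
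\item For $s\in A\exp(\R Y_0)$ and almost every $x$, we have $\iota_{sx}\circ s=\cA(s,x)\iota_x$ with $\cA(s,x)\in L$. The integral $\int\log|\cA(s,x)|\,d\mu$ is locally bounded in $s$.
\item For some central $\delta\in L$,
\[
\int\log|\delta^{-n}\cA(b^n,x)|\,d\mu=o(n),\qquad\int\log|\cA(a_0^n,x)|\,d\mu=o(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the charts of (K5), let $\kappa$ be the largest weight of a coordinate on $E^\chi$. Let $\cV_x$ be the space of polynomials on $W(x)$ of weighted degree at most $\kappa$ that vanish at $x$. Let $\iota_x\colon W(x)\to\cV_x^*$ be evaluation. By (K5), the family $\cV_x$ is $A$-equivariant and $\R\oplus\cV_x$ depends only on the leaf. This gives $\Phi_{x,y}$.

The space $\cV_x$ contains the $E^\chi$-coordinates and involves no others. So the image of $\iota_x$ is a polynomial graph over $E^\chi$, and its fibers are the affine subspaces parallel to the fast subspace. These are the fast stable leaves: distances along them contract at the fast rates, while distances between different fibers contract at rate at most $\kappa$. The restriction of $\iota_y$ to $C(y)$ is a local diffeomorphism onto the image near $y$, uniformly for $y$ in a Lusin set. Since $b$ contracts both $C(y)$ and the image, recurrence makes it a global diffeomorphism. This proves (a).

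An element $v\in\exp(\R Y_0)$ preserves each fast stable leaf. So it fixes each function in $\cV_x$, and $\cV_{vx}=\cV_x$. For large $r$, the space $\cV_x$ is an equivariant subquotient of the space of $r$-jets at $x$ of functions on $X$. With the induced norm, the cocycle on $\cV^*$ is log-integrable. Its Lyapunov exponents are sums of exponents in $\chi$, so they lie in $\chi$. Distinct ones remain distinct on $\ker\beta$, which commutes with $v$. Hence $v$ preserves the Oseledec splitting of $\cV^*$. Choose measurable orthonormal frames of the Oseledec spaces. Then (b) holds, and (c) is the $L^1$ convergence in the subadditive ergodic theorem.
\end{proof}

\subsection{Partitions and entropy}
Let $\eta$ be the partition into ergodic components of $\ker\chi$. The group $A$ permutes its atoms. By Mautner's lemma, $\exp(\R Y_0)$ preserves almost every component. We write $\mu^W_x$ and $\mu_x^C$ for the leafwise measures of the component $\mu^\eta_x$. They are Radon measures on the leaves, defined up to scale.

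Fix a Borel partition $\xi$ subordinate to $W$ with $b\inv\xi\prec\xi$, as in \cite{LY,BRW2}. Almost every atom $\xi(x)$ is a bounded neighborhood of $x$ in $W(x)$, the atoms of $b^n\xi$ shrink to points, and $H_\mu(\xi\mid b\inv\xi)=h_\mu(b)<\infty$. Intersecting atoms with leaves of $S$ or $C$ gives partitions of the same kind for those foliations. Let $h(W)$, $h(S)$, and $h(C)$ be the entropies of these three partitions conditioned on $\eta$. By \cite[Thm.~13.1]{BRW2}, entropy along an invariant foliation, conditioned on an invariant partition, is the sum of the contributions of its coarse Lyapunov subfoliations. Thus
\begin{equation}\label{e:add}
h(W)-h(S)=h(C).
\end{equation}

For an automorphism $\Theta$ and an invariant $\sigma$-algebra $\sZ$, write
\[
h(\zeta\mid\sZ)=H\Bigl(\zeta\Bigm|\bigvee_{j\ge1}\Theta^{-j}\zeta\vee\sZ\Bigr),\qquad\zeta^\Z=\bigvee_{j\in\Z}\Theta^j\zeta.
\]
If $h(\zeta)$ and $h(\zeta')$ are finite, then
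\begin{equation}\label{e:AR}
h(\zeta\vee\zeta'\mid\sZ)\le h(\zeta\mid\sZ)+h(\zeta'\mid\zeta^\Z\vee\sZ),
\end{equation}
with equality if $\zeta'$ is a finite partition \cite[\S3.4]{BRH}.

\section{The invariance principle along leaves}\label{s:inv}

In the language of \cite{BRH}, the left side of \eqref{e:add} is a transverse entropy and the right side is a standard one. We show that their equality forces holonomy invariance.

\begin{proposition}\label{p:inv}
For $x,y$ in a conull set, lying in the same leaf of $W$ and the same atom of $\eta$, the measures $(\iota_x)_*\mu^C_x$ and $(\iota_x)_*\mu^C_y$ are proportional.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:model}, $[y,z]=S(y)\cap C(z)$ is a single point for typical $y,z\in W(x)$. The union of the typical $C$-leaves in $W(x)$ is thereby a product, with coordinates $[y,x]\in C(x)$ and $[x,y]\in S(x)$. This product structure is preserved by $b$. It suffices to show that $\mu^W_x$ is a product measure.

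\medskip\noindent\textit{Step 1: an inequality.}
Let $\rho=\mu_x^{\xi\vee\eta}$, and let $\rho^S_y$ and $\rho^C_y$ be its conditional measures on leaves of $S$ and $C$. Let $\nu$ be the image of $\rho\times\rho$ under the bracket; this is the product of the two marginals of $\rho$. Put $D_n(y)=(b^n\xi)(y)$ and
\[
p_n(y)=\rho(D_n(y)),\qquad p^S_n(y)=\rho^S_y(D_n(y)),\qquad p^C_n(y)=\rho^C_y(D_n(y)).
\]
The functions $\varphi_n=\log(p_n^Sp_n^C/p_n)$ are the Birkhoff sums of $\varphi_1$ under $b\inv$. By \eqref{e:add}, $\int\varphi_1\,d\mu=0$.

There is a set $E$ of positive measure such that $[y,z]\in\xi(y)$ whenever $y,z\in E$ lie in one atom of $\xi\vee\eta$. To find it, take a Lusin set on which atoms contain leaf balls of a fixed radius and the bracket is uniformly continuous. Then keep a part of small leafwise diameter in each atom.

Let $D$ be an atom of $b^n\xi$ with $\rho(D)>0$, and let $B=D\cap b^nE\cap\eta(x)$. Set $B^S=\{y:\rho_y^S(B)>0\}$, and define $B^C$ in the same way. Disintegrating $\rho$ gives
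\[
\int_B\frac{d\rho}{p_n^S}\le\rho(B^S),\qquad\int_B\frac{d\rho}{p_n^C}\le\rho(B^C).
\]
By the choice of $E$ we have $[B^S,B^C]\subset D$, so $\rho(B^S)\rho(B^C)\le\nu(D)$. The Cauchy--Schwarz inequality, summed over $D$, yields
\begin{equation}\label{e:hell}
\int_{b^nE}e^{-\varphi_n/2}\,d\rho\le\sum_D\sqrt{\rho(D)\nu(D)}\le1.
\end{equation}

\noindent\textit{Step 2: non-singularity.}
Suppose $\rho\perp\nu$ for almost every $x$. Since the atoms shrink to points, the sum in \eqref{e:hell} tends to zero. Hence $\epsilon_n=\int_{b^nE}e^{-\varphi_n/2}\,d\mu\to0$. Let $\tau_k$ be the $k$th return time to $E$ under $b\inv$, and let $\mu_E$ be the normalized restriction of $\mu$. By Kac's formula, $\int\varphi_{\tau_k}\,d\mu_E=0$ and $\int\tau_k\,d\mu_E=k/\mu(E)$. Jensen's inequality gives
\[
e^{-1/\mu(E)}\le\frac1K\sum_{k=1}^K\int e^{-\varphi_{\tau_k}/2-\tau_k/K}\,d\mu_E\le\frac1{K\mu(E)}\sum_{n\ge1}e^{-n/K}\epsilon_n.
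\]
The right side tends to zero as $K\to\infty$, a contradiction.

\medskip\noindent\textit{Step 3: product structure.}
By Step 2, $\frac{d\nu}{d\rho}(y)>0$ on a set of positive measure. At almost every such $y$, the martingale theorem shows that the normalized restrictions of $\rho$ and $\nu$ to $D_n(y)$ become close in total variation. Apply $b^{-n}$. The conditional measure at $b^{-n}y$ is then within $o(1)$ of the restriction of a product measure to $\xi(b^{-n}y)$. By ergodicity, almost every $\mu_x^{\xi\vee\eta}$ is a limit in total variation of such restrictions.

The sets $D^k=b^{-k}\xi(b^kx)$ increase to $W(x)$. Choose finite product measures $\nu_k$ with $|\mu^W_x-\nu_k|(D^k)<2^{-k}$, and one product measure dominating them all. With respect to it, $\mu_x^W$ has a density $f$, and the densities of the $\nu_k$ converge to $f$ almost everywhere. The identity $f(s,t)f(s',t')=f(s,t')f(s',t)$ passes to the limit, so $\mu^W_x$ is a product.
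\end{proof}

\section{Proof of the main technical theorem}\label{s:main}

\subsection{Symmetries of leafwise measures}
Let $\sigma(x)$ be the class, up to scale, of the Radon measure $(\iota_x)_*\mu_x^C$ on $\R^D$. For $x,y$ as in Proposition~\ref{p:inv} we have $\sigma(y)=\Phi_{x,y}\sigma(x)$. Together with $A$-equivariance, this gives
\begin{equation}\label{e:equiv}
\sigma(sx)=\cA(s,x)\sigma(x)\qquad\text{for }s\in A\exp(\R Y_0)\text{ and almost every }x.
\end{equation}

Let $\mathcal G_x$ be the stabilizer of $\sigma(x)$ in the affine group of $\R^D$. It is a closed subgroup. Its orbit through $0$ lies in the support of $\sigma(x)$, hence in $\iota_x(C(x))$. Define $O(x)\subset C(x)$ to be the preimage of $\mathcal G_x^\circ\cdot0$. For $\mu^C_x$-almost every $y$, the manifold $O(y)$ corresponds to the $\mathcal G_x^\circ$-orbit of $\iota_x(y)$. By Fubini's theorem, a Borel subset of $C(x)$ is $\mu_x^C$-null if and only if it has zero volume in $O(y)$ for $\mu_x^C$-almost every $y$. This proves Theorem~\ref{t:tech}(a).

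The subspaces $\mf v=T_x\cap\mf g$ and $\mf p=D\pi(T_x)$ of $\mf u^\chi$ are $\Ad(A)$-equivariant in $x$. Recurrent points of a split torus in a Grassmannian are fixed. So both subspaces are spanned by root vectors, and by ergodicity they are constant.

Let $Y\in\mf v\cap\mf g^\gamma$. By (a) and continuity, the vector field $Y$ is everywhere tangent to $O(x)$. The time for which its flow line through $x$ remains in $O(x)$ is positive, and $b$ multiplies it by $e^{\gamma(b)}\ne1$. By recurrence this time is infinite. The description of null sets above shows that $\exp(tY)$ preserves the measure class of almost every $\mu^C_x$. It therefore preserves the class of $\mu$ and the atoms of $\eta$. A nonsingular flow acts continuously on $L^1(\mu)$, so $\|\exp(tY)_*\mu-\mu\|\to0$ as $t\to0$. Conjugation by $b$ shows that this norm is unchanged when $t$ is multiplied by $e^{\gamma(b)}$. Hence it vanishes, which proves (c).

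Similarly, $D\pi$ maps every tangent space of $O(x)$ into $\mf p$, and maps onto $\mf p$ near $x$. The invariant distribution $\mf p$ on $G/\Gamma$ thus has an integral manifold, so $\mf p$ is a subalgebra. With $P=\exp\mf p$,
\begin{equation}\label{e:P}
\pi(O(x))\subset P\pi(x).
\end{equation}
It remains to prove that $P=U^\chi$.

\subsection{Key inequalities}
We record $\sigma(x)$ only up to a bounded random change of frame. Let $(g_j)_{j\in\Z}$ be independent of each other and of $y\sim\mu$, and distributed by normalized Haar measure on $\{g\in L:|g|\le2\}$. Fix $m\ge1$ and let $\Theta=b^m\times\text{shift}$ on $X\times L^\Z$. Let $\sZ$ be the invariant $\sigma$-algebra generated by
\[
Z_j=\bigl(g_j\sigma(b^{mj}y),\ \eta(b^{mj}y)\bigr),\qquad j\in\Z.
\]
Let $\sB\subset\sX$ be the factors given by $G/\Gamma$ and $X$. Write $h(\sB\mid\sZ)$ for the relative entropy of $\Theta$ on $\sB$, and similarly for other factors. For a connected subgroup $V$ normalized and contracted by $b$, let $J(V)$ be the logarithm of the Jacobian of $\Ad(b\inv)$ on its Lie algebra. The Haar entropy of $b$ is $J(U^\chi U_S)$. We show:
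\begin{enumerate}[label=(\Roman*)]
\item $h(\sB\mid\sZ)\le mJ(PU_S)$;
\item $h(\sB\mid\sZ)\ge mJ(U^\chi U_S)-o(m)$ as $m\to\infty$.
\end{enumerate}
Together these force $P=U^\chi$, which is Theorem~\ref{t:tech}(b).

\subsection{Proof of inequality (I)}
Consider two typical points in one atom of $\xi\vee\sZ$, lying over $x,y\in X$. Then $\sigma(y)=g\sigma(x)$ for some $g\in L$. So $\Phi_{x,y}\inv g$ lies in $\mathcal G_x$, and it sends $0$ to $\iota_x(y)$. The group $\mathcal G_x$ has countably many components. By \eqref{e:P}, the projection of the atom to $G/\Gamma$ is carried by countably many orbits of $PU_S$.

Let $\zeta$ be a partition of $G/\Gamma$ subordinate to the orbits of $PU_S$, with $b\inv\zeta\prec\zeta$. Then $\zeta^\Z=\sB$ and $h(\zeta)=mJ(PU_S)$; see \cite[\S7]{EL}. We have just shown that $\zeta$ is essentially countable on each atom of $\xi\vee\sZ$, so its conditional information function $\phi$ is finite. The information functions defining $h(\xi\vee\zeta\mid\sZ)$ and $h(\xi\mid\sZ)$ are non-negative and differ by the coboundary $\phi-\phi\circ\Theta$. Hence these entropies agree. By \eqref{e:AR},
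\begin{equation}\label{e:up}
h(\xi\mid\sZ)\le mJ(PU_S)+h(\sX\mid\sB\vee\sZ).
\end{equation}

Next let $\mathcal Q$ be a finite $\sZ$-measurable partition. Use \eqref{e:AR} in both orders, together with $h(\xi)=h(\sX)$ and $\xi^\Z=\sX$:
\[
h(\sX)+h(\mathcal Q\mid\sX)=h(\xi\vee\mathcal Q)\le h(\mathcal Q)+h(\xi\mid\mathcal Q^\Z).
\]
By the Abramov--Rokhlin formula, the left side is $h(\mathcal Q)+h(\sX\mid\mathcal Q^\Z)$. Letting $\mathcal Q$ increase to $\sZ$ gives
\[
h(\xi\mid\sZ)\ge h(\sX\mid\sZ)=h(\sB\mid\sZ)+h(\sX\mid\sB\vee\sZ).
\]
All these terms are finite, so comparison with \eqref{e:up} proves (I). \qed

\subsection{Proof of inequality (II)}
Write $I(\cdot\,;\cdot)$ for mutual information. Suppose $R$ is an $L$-valued function of a random variable $\omega$, and $g$ is distributed as $g_0$ and independent of $\omega$. Then
\begin{equation}\label{e:info}
I(\omega;gR)\le c_L\bigl(1+\E\log|R|\bigr).
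\end{equation}
Indeed, $L$ is unimodular and $|g|^{-k}$ is Haar-integrable for large $k$. The left side is at most the mean Kullback--Leibler divergence of the conditional law of $gR$ from the probability measure proportional to $|g|^{-k}dg$. That conditional law has bounded density and is supported where $|g|\le2|R|$.

Let $\mathcal P$ be a finite partition of $G/\Gamma$ with compact, piecewise smooth boundary. Let $\Pi_n$ be the $\mathcal P$-name of $\pi(y)$ under $b$ at times $0,\dots,mn-1$. We claim that, for fixed $m$,
\begin{equation}\label{e:Z0}
I(\Pi_n;Z_0)=o(n).
\end{equation}
To see this, realize $y$ as $a_0^tvx$. Here $x\sim\mu$, and $v=\exp(sY_0)$ with $s$ uniform in $[0,1]$ and independent of $x$. We take $t=Kn$ for a large integer $K$. By \eqref{e:equiv}, and since $\eta(y)=\eta(x)$, the variable $Z_0$ is determined by $x$ and $g_0\cA(a_0^tv,x)$. So
\[
I(\Pi_n;Z_0)\le I(\Pi_n;x)+I\bigl((x,v);\,g_0\cA(a_0^tv,x)\bigr).
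\]
The last term is $o(n)$, by \eqref{e:info} and Lemma~\ref{l:model}.

For the first term we use irreducibility of $\Gamma$. Each simple factor of $G$ has a spectral gap on $L^2_0(G/\Gamma)$. Hence there is $c>0$ such that
\[
|\langle gf,f\rangle|\le\|\Ad g\|^{-c}\mathcal S(f)^2
\]
for smooth $f$ of mean zero, where $\mathcal S$ is an $L^2$ Sobolev norm \cite{KM,KeS}. Expanding the square, we find $c'>0$ such that the $L^2$ norm of $\E_vf(a_0^tv\,\cdot)$ is $O(e^{-c't}\mathcal S(f))$.

The name $\Pi_n$ takes $e^{O(n)}$ values. Convolve the indicator function of each value with a bump function on $G$ of width $e^{-c''n}$. For $c''$ large, the total $L^1$ error tends to zero, and the Sobolev norms are $e^{O(n)}$. So for $K$ large, the law of $\Pi_n$ given $x$ is on average within $o(1)$ of its unconditional law, in total variation. Since there are $e^{O(n)}$ values, $I(\Pi_n;x)=o(n)$. This proves \eqref{e:Z0}.

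Put $R_m=\delta^{-m}\cA(b^m,\cdot)$. As $\delta$ is central, $Z_{j+1}$ is determined by $Z_j$ and
\[
\Delta_j=g_{j+1}R_m(b^{mj}y)g_j\inv.
\]
The chain rule, \eqref{e:info}, and \eqref{e:Z0} give
\begin{align*}
I(\Pi_n;Z_0,\dots,Z_n)&\le I(\Pi_n;Z_0)+\sum_{j=0}^{n-1}I\bigl((y,g_0,\dots,g_j);\Delta_j\bigr)\\
&\le o(n)+nc_L\bigl(2+\E\log|R_m|\bigr).
\end{align*}
On the other hand,
\[
\limsup_{n\to\infty}\frac1nH(\Pi_n\mid Z_0,\dots,Z_n)\le h(\sB\mid\sZ).
\]
To see this, expand by the chain rule, keep in each term only the conditioning within a fixed distance in time, and then let that distance grow. We conclude that
\[
h(\sB\mid\sZ)\ge m\,h(b,\mathcal P)-c_L\bigl(2+\E\log|R_m|\bigr).
\]
The last term is $o(m)$ by Lemma~\ref{l:model}(c), and does not depend on $\mathcal P$. Taking the supremum over $\mathcal P$ proves (II), and completes the proof of Theorem~\ref{t:tech}. \qed

\section{Heisenberg groups of slow growth}\label{s:heis}

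We prove Theorem~\ref{t:heis}. Put $d=\dim M$, $s=3d+10$, and $r=s+3$. Below, $c$ denotes exponents depending only on $d$. Fix $\epsilon>0$ small in terms of $d$. For large $T$ let $K=T^\epsilon$. Then $f^n$, $g^n$, and $z^n$ have $C^r$ norm at most $K$ whenever $|n|\le T^2$. Call a map \textbf{$\delta$-small} on a set if it moves each point of the set by at most $\delta$.

\subsection{An estimate for powers}
Suppose $w,w^2,\dots,w^n$ have $C^2$ norm at most $K$ and are $K^{-7}$-small on $B(x,K^{-4})$. Then
\begin{equation}\label{e:pow}
\operatorname{dist}(wy,y)\le\frac2n\operatorname{dist}(w^ny,y)\qquad\text{for }y\in B(x,K^{-3}/2).
\end{equation}
Indeed, in exponential coordinates Taylor's formula gives $D_xw^j=\mathrm{Id}+O(K^{-3})$. So $Dw^j=\mathrm{Id}+O(K^{-2})$ on $B(x,K^{-3})$. Now write $w^ny-y=\sum_{j<n}\bigl(w^j(wy)-w^j(y)\bigr)$.

\subsection{Locally small powers of the commutator}

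\begin{lemma}\label{l:loc}
For each $x\in M$ there is a positive integer $m(x)\le K^c$ such that $z^{m(x)}$ is $K^cT\inv$-small on $B(x,K^{-3}/2)$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space. Among $K^c$ powers of $g$, two have Taylor coefficients at $x$, up to order $r-1$, that agree to within $K^{-r}$. These two maps differ by $O(K^{1-r})$ on $B(x,K\inv)$. So some $g^p$ with $1\le p\le K^c$ is $K^{-s}$-small on $B(x,K\inv)$.

Cover $M$ by $n_0=O(K^{3d})$ sets of diameter $K^{-3}$. One of them contains $f^ix$ for at least $T/n_0$ integers $i\in[0,T]$. Let $R$ be the set of differences of these integers. For $k\in R$, the map $f^k$ sends $B(x,K^{-3})$ into $B(x,2K^{-2})$. Since $f^{-k}g^pf^k=g^pz^{\pm pk}$ and $R=-R$, each $z^{pk}$ with $k\in R$ is $2K^{2-s}$-small on $B(x,K^{-3})$.

Let $q=\gcd R$ and $\ell=\max R$. Then $q=O(n_0)$ and $T/\ell=O(n_0)$. The image of $R$ generates $q\Z/\ell\Z$ and has density at least $1/(2n_0)$ in it. Unit balls centered at every third vertex of a geodesic are disjoint, so the Cayley graph has diameter $O(n_0)$. Therefore every multiple of $q$ in $[0,T]$ is a sum of $O(n_0)$ elements of $R$.

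Adding displacements, we see that the first $\lfloor T/q\rfloor$ powers of $z^{pq}$ are $O(K^{-8})$-small on $B(x,K^{-3}/2)$. Apply \eqref{e:pow} and set $m(x)=pq$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:heis}}
Fix $c$ as in Lemma~\ref{l:loc}. For $1\le m\le K^c$ and $x\in M$ we claim:
\begin{equation}\label{e:boot}
\begin{gathered}
\text{if $z^m$ is $T^{-1/4}$-small on $B(x,2K^{-4})$,}\\
\text{then $z^m$ is $T^{-1/2}$-small on $B(x,K^{-3}/4)$.}
\end{gathered}
\end{equation}
Indeed, the first $m(x)$ powers of $z^m$ are then $K^{-7}$-small on $B(x,K^{-4})$. By Lemma~\ref{l:loc}, $z^{m\,m(x)}$ is $K^{2c}T\inv$-small on $B(x,K^{-3}/4)$. So \eqref{e:pow} gives the claim.

Fix a large $T$ and a point $x_0$, and let $m=m(x_0)$. The hypothesis of \eqref{e:boot} holds at $x_0$. Whenever it holds at $x$, it holds at every point within $K^{-3}/8$ of $x$. Since $M$ is connected, $z^m$ is $T^{-1/2}$-small on all of $M$.

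This is the hypothesis of \eqref{e:boot} with $T$ replaced by $T^2$ and with the same $m$. Repeating, we find that $z^m$ is $\delta$-small on $M$ for every $\delta>0$. Hence $z^m$ is the identity. \qed

\end{document}
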